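\documentclass[11pt, oneside]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PI}{\mathbb{P}\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fp}{\mathfrak{p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
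\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{The Picard Group of Franke's Model at All Heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that the Picard group of Franke's algebraic model for the
$E(n)$-local stable homotopy category is infinite cyclic if $p>n+1$ and
uncountable otherwise. The vanishing theorem behind the first statement also
shows that every invertible $E(n)$-local spectrum is a sphere if $p>n+1$.
\end{abstract}

\section*{Introduction}

Chromatic homotopy theory approaches spectra through the $E(n)$-local
categories $\Ho(L_n\mathcal S)$, one for each prime $p$ and height $n$. These
look increasingly algebraic as $p$ grows. Franke \cite{Fra96} proposed a
precise algebraic counterpart: the derived category $D^1(\cA)$ of
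quasi-periodic chain complexes of $E(n)_*E(n)$-comodules.

Barnes and Roitzheim \cite{BarRoi11} equipped $D^1(\cA)$ with a symmetric
monoidal product. For $n=1$ and $p$ odd they proved
$\pic(D^1(\cA))\cong\zz$, using Ganter's comparison with the smash product
\cite{Gan07}, and they asked for a direct calculation at higher heights.
Barthel, Schlank and Stapleton \cite{BSS20} obtained the same answer at each
height for almost all primes. Heard \cite{Hea22} then gave a direct proof for
$2p-2>n^2+n$, which is the best result we know of. This is also the range in
which Hovey and Sadofsky \cite{HovSad99} showed
$\pic(\Ho(L_n\mathcal S))\cong\zz$. In a slightly smaller range the two
categories are monoidally equivalent, by work of Barkan \cite{Bar23}.

We determine exactly when the theorem of Barnes and Roitzheim holds. For every
prime $p$ and every $n\ge1$, Theorem \ref{main} says that
\[
\pic(D^1(\cA))\cong\zz \quad\text{if and only if}\quad p>n+1,
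\]
and that the group is uncountable in all other cases. Our argument also
improves the topological theorem. In Theorem \ref{top} we obtain
\[
\pic(\Ho(L_n\mathcal S))\cong\zz\quad\text{for } p>n+1.
\]

On both sides, the obstructions to an invertible object being a shift of the
unit lie in the groups $\Ext^{s+1,s}_{E(n)_*E(n)}(E(n)_*,E(n)_*)$ with $s$ a
positive multiple of $2p-2$, see \cite{HovSad99, KamShi04, Hea22}. The quadratic
bound places all of these above the horizontal vanishing line. Just outside
that range, Biedermann \cite{Bie07} reduced the topological problem to a single
Ext group, and the cases $(p,n)=(5,3)$ and $(7,4)$ were related to Smith--Toda
complexes in \cite{KKOS21}. To go further one has to calculate below the
vanishing line. We do so in Theorem \ref{ext}: if $p>n+1$ and $0<t<p(2p-2)$,
then $\Ext^{*,t}$ contains nothing but the $\alpha$-family.

The calculation takes place on the stack of Zink's displays \cite{Zin02}, which
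Lawson \cite{Law10} brought into chromatic homotopy theory. Its cohomology is
the trace of a functor that divides weights by $p$, and we show that in suitable
cases this functor is locally nilpotent. The idea is modelled on Anderson's
trace formula \cite{And00}, and is related to the approach of Bendel, Nakano and
Pillen to finite groups of Lie type \cite{BNP12}. We then use the Cartier
operator to lower pole orders, as one uses $U_p$ in Hida theory
\cite{BoxPil22}. For $p\le n+1$ we instead use the torsion in the Morava
stabiliser groups to twist the differential of the unit.

\subsubsection*{Organisation}
Section \ref{franke} recalls Franke's model and identifies the obstruction
groups. Section \ref{traces} gives a general vanishing criterion, and Section
\ref{witt} collects the estimates on weights that are needed to check it. We
apply the criterion to displays in Section \ref{displays} and deduce the Ext
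calculation in Section \ref{cartier}.

The next two sections concern small primes and are independent of Sections
\ref{traces}--\ref{cartier}. We construct a periodicity class in Section
\ref{periodicity} and exotic invertible objects in Section \ref{twisting}. The
statements about Picard groups are assembled in Section \ref{picard}.

\section{Franke's model}\label{franke}

We fix notation and reduce one half of the problem to an Ext calculation.
Throughout, $q=2p-2$ and $n\ge1$. Let $\cA$ be the category of graded
$E(n)_*E(n)$-comodules, with unit $\cI=E(n)_*$, and let $T$ raise internal degree
by one. A \textbf{quasi-periodic chain complex} is a complex $X$ in $\cA$ with an
isomorphism $TX\cong X[1]$. Equivalently, it is a module over
\[
\PI=\cI[\tau^{\pm1}],
\]
where $\tau$ has homological degree $1$ and internal degree $-1$. Inverting
quasi-isomorphisms gives $D^1(\cA)$. By \cite{BarRoi11} this is symmetric
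monoidal under the derived tensor product over $\PI$, for all $p$ and $n$. We use
the underlying $\infty$-categories when forming limits.

Even comodules are the same as quasi-coherent sheaves on the stack $\cM_n$ of
$p$-local formal groups of height at most $n$. We write
\[
\h_n^{s,t}=\Ext^{s,t}_{\cA}(\cI,\cI)=\h^s(\cM_n,\omega^{t/2}).
\]
This group vanishes unless $q$ divides $t$. If $p>n+1$, it also vanishes for
$s>n^2+n$ \cite[Theorem 5.1]{HovSad99}.

The derived category $D(\cA)$ is left complete at every prime
\cite[Remark 2.6]{Pst21}. By flat descent it is therefore the limit of the
derived categories of the rings $E(n)_*E(n)^{\otimes\bullet}$. In particular, a
module over a commutative algebra in $D(\cA)$ is invertible if and only if it is
invertible after forgetting the coaction.

The next two statements are known in substance, compare
\cite{HovSad99, BakRic05, Hea22}.

\begin{lemma}\label{homology}
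If $X\in D^1(\cA)$ is invertible, then $\h_0(X[i])\cong\cI$ for exactly one
$i\in\zz$.
\end{lemma}

\begin{proof}
Forgetting the coaction makes $X$ an invertible dg module over the regular graded
ring $E(n)_*$, so it has finitely generated homology. Localise at a homogeneous
prime and take the Koszul complex of $X$ on a regular system of parameters. This
has one-dimensional homology over the graded residue field. Removing the
parameters one at a time, Nakayama's lemma shows that the homology remains in one
parity and that the parameters act regularly on it. So $\h_0X$ is locally free of
rank one, and it is free because $E(n)_*$ is factorial.

Let $m$ be a generator. By \cite{HovStr05}, every non-zero comodule has a
non-zero primitive, and the proper invariant radical ideals of $E(n)_*$ are the
$I_h=(p,v_1,\dots,v_{h-1})$. If $fm\ne0$ is primitive, then $(f)$ is invariant,
so $f$ is a unit times a power of $p$. Hence $\h_0X$ has a primitive generator.
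Uniqueness of $i$ follows since the primitives of $\cI$ lie in degree zero.
\end{proof}

\begin{proposition}\label{obstruction}
If $\h_n^{s+1,s}=0$ for all $s\ge1$, then $\pic(D^1(\cA))\cong\zz$, generated by
$\PI[1]$.
\end{proposition}

\begin{proof}
Let $X$ be invertible with $\h_0X\cong\cI$, so that $\h_sX\cong T^{-s}\cI$. The
obstructions to lifting $\cI\to\h_0X$ up the Postnikov tower of the connective
cover of $X$ lie in $\Ext^{s+1}(\cI,\h_sX)=\h_n^{s+1,s}$. By left completeness we
obtain a map $\cI\to X$. Its adjoint $\PI\to X$ is a quasi-isomorphism.
\end{proof}

\section{Traces of nilpotent functors}\label{traces}

This section contains the criterion from which our vanishing results come. Let
$J$ be an affine group scheme over $\ff_p$, not necessarily of finite type, whose
simple modules are absolutely simple. Write $D^b(J)$ for the bounded derived
category of finite-dimensional $J$-modules, and $\Hom$ for its mapping complexes.
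An endofunctor $\Phi$ is \textbf{locally nilpotent} if each object is killed by
some power of $\Phi$.

\begin{proposition}\label{trace}
Let $\cK$ be a $J\times J$-module and put
$\Phi M=\RG(1\times J,\cK\otimes M)$, where the second factor acts on $M$.
Suppose that $\Phi$ is a locally nilpotent endofunctor of $D^b(J)$. Then
$\h^*(J,\cK)=0$ for the diagonal action.
\end{proposition}

\begin{proof}
We write $\int^M$ for the derived coend over $\ff_p$, that is, the cyclic bar
construction. The $J\times J$-module $\cO(J)$ is induced from the trivial module
of the diagonal. Its finite-dimensional submodules make it an ind-object of
$D^b(J\times J)$, and evaluation gives a map of ind-objects
\[
\int^{M\in D^b(J)}M^*\boxtimes M\longrightarrow\cO(J).
\]
Applying $\Hom(M_1^*\boxtimes M_2,-)$ gives the composition map
\[
\int^M\Hom(M,M_1)\otimes\Hom(M_2,M)\longrightarrow\Hom(M_2,M_1),
\]
which is an equivalence by the Yoneda lemma. All simple $J\times J$-modules are
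external products, so the first map is an equivalence too. Now apply the
extension of $\RG(J\times J,\cK\otimes-)$ to ind-objects. Cohomology commutes with
filtered colimits of modules, so Shapiro's lemma gives
\[
\RG(J,\cK)\simeq\int^{M\in D^b(J)}\Hom(M,\Phi M).
\]
Let $\mathcal C_r$ be the kernel of $\Phi^r$ and let $X_r$ be the same coend
taken over $\mathcal C_r$. Since $\Phi\mathcal C_r\subseteq\mathcal C_{r-1}$, two
more uses of the Yoneda lemma give
\[
X_r\simeq\int^{M\in\mathcal C_r}\int^{M'\in\mathcal C_{r-1}}
\Hom(M',\Phi M)\otimes\Hom(M,M')\simeq X_{r-1}.
\]
Thus every $X_r$ is zero, and so is their colimit $\RG(J,\cK)$.
\end{proof}

\section{Witt vector groups}\label{witt}

We now introduce the groups to which Proposition \ref{trace} will be applied.
\emph{From here until the end of Section \ref{cartier} we assume $p>n+1$, and
$n\ge2$ unless stated otherwise.}

Let $W$ be the Witt ring scheme over $\ff_p$, with its operators $F$ and $V$. Put
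$G=\GL_n$ and $K=G(W)$. Matrices are written in blocks of sizes $1$ and $n-1$.
Let $P$, $P'$ and $L$ be the block upper triangular, block lower triangular and
block diagonal subgroups of $G$, and let $J$ and $J'$ be the preimages of $P$ and
$P'$ in $K$. These preimages are extensions of $L$ by pro-unipotent groups. There
is a homomorphism
\[
\sigma\colon J\longrightarrow K,\qquad
\begin{pmatrix}a&b\\ Vc&d\end{pmatrix}\longmapsto
\begin{pmatrix}Fa&pFb\\ c&Fd\end{pmatrix}.
\]
As $F$ is faithfully flat and $pF=VF^2$, it is faithfully flat onto $J'$. Let $Z$
be its kernel. Derived induction along $\sigma$ is
\[
\sigma_*M=\Ind\RG(Z,M),
\]
where $\Ind$ denotes derived induction from $J'$ to $K$. On modules inflated from
$P'$, this is derived induction from $P'$ to $G$. We restrict $K$-modules to $J$
without further notation.

Weights are taken for the Teichm\"uller diagonal torus, and lie in
$\zz^n=\bigoplus\zz\eps_i$. The weights of a complex are those of its cohomology.
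A weight is \textbf{polynomial} if its coordinates are non-negative, and its
\textbf{degree} is the sum of its coordinates. The standard representation of $P$
contains a line $\omega$ of weight $\eps_1$. We call the quotient $Q$ and put
$\Theta=Q\otimes\omega^{-1}$.

\begin{lemma}\label{sharp}
Let $P^\sharp$ be the kernel of $F$ on $P(W)$ and let $\fp=\Lie P$. Then
$\RG(P^\sharp,M)$ is computed by the Chevalley--Eilenberg complex
$M\otimes\Lambda^*\fp^*$. The same holds with $G$ in place of $P$, and for the
additive groups $W[F]^m$.
\end{lemma}

\begin{proof}
The action of $W$ on $W[F]$ factors through $\mathbb G_a$, and $W[F]$ is the
divided power hull of zero in $\mathbb G_a$ \cite[Section 3.2]{Dri24}. Hence
$P^\sharp$, the group of matrices $1+x$ with $x\in\fp\otimes W[F]$, is the divided
power hull of the identity in $P$. Its divided power de Rham complex
$\cO(P^\sharp)\otimes\Lambda^*\fp^*$ is an injective resolution of $\ff_p$ by the
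Poincar\'e lemma. Tensor with $M$ and take invariants. The other cases are
identical.
\end{proof}

\begin{lemma}\label{weights}
Let $M\in D^b(J)$.
\begin{enumerate}
\item The complex $\RG(Z,M)$ lies in $D^b(J')$. Its weights have the form
$\nu+\gamma$, where $\nu\in\zz^n$ and $p\nu=\lambda+\delta$ for a weight $\lambda$
of $M$. Here $\gamma$ is a sum of distinct weights $\eps_i-\eps_1$, and $\delta$
has degree zero, $\delta_1\le0$ and $|\delta_i|\le n-1$ for all $i$.
\item The complex $\sigma_*M$ lies in $D^b(K)$. Each of its weights has the same
degree as some such $\nu$, and has all coordinates between $\min_i\nu_i$ and
$\max_i\nu_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $Z$ is given by $Fa=1$, $Fd=1$, $c=0$ and $F^2b=0$. So $b\mapsto Fb$
makes it an extension of $W[F]^{n-1}$ by $P^\sharp$. By Lemma \ref{sharp} and the
Hochschild--Serre spectral sequence, the torus of $J$ acts on $\h^*(Z,M)$ with
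weights $\lambda+\delta+p\gamma$, where $\delta$ is a weight of $\Lambda^*\fp^*$.
Since $\sigma$ is the $p$th power map on the torus, the first part follows.

For the second part, filter by characters $\mu$ of the lower triangular Borel
subgroup. By the strong linkage principle \cite[II.6.13]{Jan03}, the derived
induction of $\mu$ to $G$ has all coordinates of all weights in the interval
\begin{equation}\label{linkage}
\bigl[\min_i(\mu_i+n-i),\ \max_i(\mu_i-i+1)\bigr].
\end{equation}
For $\mu=\nu+\gamma$ this lies between $\min_i\nu_i$ and $\max_i\nu_i$.
\end{proof}

\begin{corollary}\label{contract}
The functor $\sigma_*$ divides degrees by $p$, and kills the summands whose degree
is not a multiple of $p$. If all coordinates of the weights of $M$ are at least
$-c$, where $c\ge0$, then those of $\sigma_*M$ are at least $-\max(c-1,0)$.
\end{corollary}

\begin{proof}
The scalar matrices split $M$ by degree, and $(c+n-1)/p<\max(c,1)$.
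\end{proof}

We need more precise information about the weights $d\eps_1$.

\begin{lemma}\label{evaluation}
Let $d\ge0$ and $Y\in D^b(J')$. Suppose that each weight $\mu\ne d\eps_1$ of $Y$
satisfies $\mu_i-i+1<d$ for all $i$. Then evaluation at the identity,
$\Ind Y\to Y$, is an equivalence on the $d\eps_1$-weight spaces.
\end{lemma}

\begin{proof}
Filter by characters as above. The derived induction of $d\eps_1$ is the $d$th
symmetric power of the standard representation, for which the claim is clear. For
the other characters both weight spaces vanish, by (\ref{linkage}).
\end{proof}

\begin{lemma}\label{block}
Let $0<d<p$ and $e\equiv-d\bmod p$. Suppose that the weights of $M\in D^b(K)$ are
polynomial of degree $d$ and do not include $d\eps_1$. Then
$\RG(Z,M\otimes\omega^e)=0$.
\end{lemma}

\begin{proof}
We may assume that $M$ is a simple $G$-module whose highest weight is a partition
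$\lambda$ of $d$ with at least two rows. By Lemma \ref{sharp} it is enough to show
that
\[
\h^*(\fp,M\otimes\omega^e)=
\Ext^*_{U(\mathfrak{gl}_n)}\bigl(U(\mathfrak{gl}_n)\otimes_{U(\fp)}\omega^d,M\bigr)
\]
is zero. The coefficients of the Capelli determinant are $G$-invariant elements of
$U(\mathfrak{gl}_n)$, and this determinant acts on a module of highest weight
$\lambda$ by $\prod_i(z+\lambda_i+n-i)$. So if the Ext groups are non-zero, then
$\sum_ix^{\lambda_i+n-i}\in\zz[x]/(x^p-1)$ takes the same value for $\lambda$ and
for $d\eps_1$. Now
\[
\sum_i x^{\lambda_i+n-i}-\sum_i x^{n-i}=(x-1)x^{n-1}\sum_{(i,l)\in\lambda}x^{l-i},
\]
where the last sum is over the boxes of $\lambda$. Multiplication by $x-1$ is
injective on the augmentation ideal. Hence the residues $l-i$ modulo $p$ are
$0,1,\dots,d-1$. But the box $(2,1)$ has residue $p-1$, a contradiction.
\end{proof}

Our first application of Proposition \ref{trace} will be used for the \'etale part
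of a $p$-divisible group.

\begin{lemma}\label{etale}
Let $h+m=n$ with $h,m\ge1$, and let $N=\Lambda^i((\ff_p^m)^{\oplus(h-1)})$ with
$i>0$. Then $\h^*(\GL_m(\zz_p),N)=0$.
\end{lemma}

\begin{proof}
Put $K_m=\GL_m(W)$, with $(g_1,g_2)$ acting on it by $u\mapsto F(g_2)ug_1^{-1}$.
By Lang's theorem the groups in question are $\h^*(K_m,\cO(K_m)\otimes N)$. So it
suffices to show that $M\mapsto F_*(N\otimes M)$ is locally nilpotent, where $F_*$
is the cohomology of the Frobenius kernel.

By Lemma \ref{sharp}, its weights are $(\lambda+\eta+\delta)/p$ with $\lambda$,
$\eta$ and $\delta$ weights of $M$, $N$ and $\Lambda^*\mathfrak{gl}_m^*$. The
coordinates of $\eta+\delta$ have absolute value at most $(h-1)+(m-1)<p-1$. Hence
only the weight zero remains after finitely many steps. One more step produces
weights which are zero and have degree $i/p$, so it produces nothing.
\end{proof}

\section{Displays}\label{displays}

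In this section we prove two vanishing theorems on the stack of displays. Let
$J\times J$ act on $K$ by $(g_1,g_2)\cdot u=\sigma(g_2)ug_1^{-1}$, and let
$\cD=[K/J]$ be the quotient by the diagonal. A $J$-module $N$ defines a vector
bundle on $\cD$ with
\[
\h^*(\cD,N)=\h^*(J,\cO(K)\otimes N).
\]
The function $v(u)=u_{11}\bmod V$ spans a copy of $\omega\boxtimes\omega^{-p}$ in
$\cO(K)$. It therefore defines a section of $\omega^{p-1}$ on $\cD$.

\begin{proposition}\label{hasse}
For $2\le k\le p-1$ we have $\h^*(\cD,\omega^{k(p-1)}\otimes\cO/v)=0$.
\end{proposition}

\begin{proof}
Put $j=k(p-1)$. For $M\in D^b(J)$ write
\[
Y(M)=\RG(Z,M),\qquad A(M)=\sigma_*(M\otimes\omega^{-p}),\qquad B(M)=\sigma_*M.
\]
Thus $B(M)$ is induced from $Y(M)$, and $A(M)$ from its twist by $-\eps_1$. The
functor attached to $\cK=(\omega^j\boxtimes1)\otimes\cO(K)/v$ is
\[
\Phi M=\operatorname{cone}\bigl(\omega^{j+1}\otimes A(M)
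\xrightarrow{\ v\ }\omega^j\otimes B(M)\bigr).
\]
We show that it is locally nilpotent.

The complexes $A(\Phi M)$ and $B(\Phi M)$ are built by applying $\sigma_*$ to twists
of $A(M)$ and $B(M)$ by powers of $\omega$. These powers are non-negative because
$j\ge p$. Furthermore, $\Phi$ takes degree $pk+d$ to degree $pk+d/p$. By Corollary
\ref{contract} we may replace $M$ by some $\Phi^rM$ and assume the following for $M$
and all its iterates: the weights of $A$ and $B$ are polynomial, of degrees $k-1$
and $k$.

The weights of $\Phi M$ are then $j\eps_1+\lambda$ with $\lambda$ polynomial of
degree $k$. Consider a weight $\nu+\gamma$ of $Y(\Phi M)$ as in Lemma \ref{weights}.
Here $\nu$ is polynomial of degree $k$ and
\[
0\ \ge\ p(\nu_1-k)=\lambda_1-k+\delta_1\ \ge\ -(k+n-1)\ >\ -2p.
\]
So there are two cases. Either $\nu=\lambda=k\eps_1$, or $\nu=(k-1)\eps_1+\eps_l$
with $l\ge2$. The second case requires $k+n-1\ge p$, and hence $k\ge3$. We conclude:
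\begin{enumerate}
\item[(i)] the weights of $Y(\Phi M)$ other than $k\eps_1$ have all coordinates at
most $k-1$;
\item[(ii)] the weight $k\eps_1$ occurs in $Y(\Phi M)$ only if $pk\eps_1$ occurs in
$\Phi M$.
\end{enumerate}
By (i), Lemma \ref{evaluation} applies with $d=k-1$ and with $d=k$. It gives
equivalences of weight spaces
\begin{equation}\label{topweight}
A(\Phi M)_{(k-1)\eps_1}\xrightarrow{\ \sim\ }Y(\Phi M)_{k\eps_1}
\xleftarrow{\ \sim\ }B(\Phi M)_{k\eps_1}.
\end{equation}
These commute with multiplication by $v$, because $v(1)=1$. Hence $pk\eps_1$ is not
a weight of $\Phi^2M$.

Now use (ii) and (\ref{topweight}) with $\Phi M$ in place of $M$. They show that
$(k-1)\eps_1$ is not a weight of $A(\Phi^2M)$ and that $k\eps_1$ is not a weight of
$B(\Phi^2M)$. Since $j+1\equiv-(k-1)$ and $j\equiv-k$ modulo $p$, Lemma \ref{block}
gives $Y(\Phi^3M)=0$. Therefore $\Phi^4M=0$, and Proposition \ref{trace} applies.
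\end{proof}

\begin{proposition}\label{tangent}
Let $N=\Lambda^r\Theta\otimes\omega^{k(p-1)}$, where $1\le r\le n-1$ and
$1\le k\le p-n$. Then $\h^*(\cD,N)=0$ and $\h^*(\cD,N[v^{-1}])=0$.
\end{proposition}

\begin{proof}
For the first statement it suffices to show that $\Psi M=\sigma_*(N\otimes M)$ is
locally nilpotent on $D^b(K)$. The weights of $N$ are polynomial of degree $k(p-1)$.
So by Corollary \ref{contract} we may assume that those of $M$ are polynomial of
degree $k$.

Let $\nu$ arise from a weight $\lambda$ of $M$ when Lemma \ref{weights} is applied
to $N\otimes M$. It is polynomial of degree $k$, and
\[
p(\nu_1-k)=\lambda_1-k-r+\delta_1<0,\qquad
p\nu_l\le\lambda_l+1+(n-1)\le p\quad(l\ge2).
\]
By the first inequality, some $\nu_l$ with $l\ge2$ is positive. The second then
forces $\lambda=k\eps_l$, $k=p-n\ge2$ and $\nu=(k-1)\eps_1+\eps_l$. So $\Psi M=0$
unless some weight of $M$ has a coordinate equal to $k$, and no weight of $\Psi M$
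has such a coordinate. Hence $\Psi^2M=0$.

For the second statement we identify the locus where $v$ is invertible. Every
element of $J$ is uniquely a product
\[
l\begin{pmatrix}1&0\\ Vc&1\end{pmatrix}\begin{pmatrix}1&b\\0&1\end{pmatrix},
\qquad l\in L(W).
\]
Suppose that $u_{11}$ is a unit. The last factor makes $u$ block lower triangular
precisely when
\[
b=\bigl(u_{11}+pF(b)u_{21}\bigr)^{-1}\bigl(u_{12}+pF(b)u_{22}\bigr).
\]
The middle factor makes a block lower triangular $u$ block diagonal precisely when
$c=(u_{22}Vc-u_{21})u_{11}^{-1}$. Both right hand sides are contractions for the
$V$-adic filtration, so both equations have unique solutions over any base ring. Thus
the locus is $[L(W)/L(W)]$, for the action $u\mapsto F(l)ul^{-1}$.

Let $\xi$ generate $\ff_p^\times$. The central element
$\operatorname{diag}(1,[\xi],\dots,[\xi])$ of $L(W)$ acts on $\cO(L(W))\otimes N$ by
$\xi^r$. This is not $1$, as $0<r<p-1$, so the cohomology vanishes.
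\end{proof}

\section{The Cartier operator}\label{cartier}

We now pass from displays to $p$-divisible groups, and from there to formal groups.
Let $\cB$ be the stack over $\ff_p$ of $p$-divisible groups $\cG$ of height $n$ and
dimension one. On it we have the bundles
\[
\omega=\omega_\cG,\qquad Q=\Lie\cG^\vee,\qquad \Theta=Q\otimes\omega^{-1},
\]
and the Hasse invariant $v=v_1$, which is a section of $\omega^{p-1}$.

\begin{theorem}[Zink \cite{Zin02}, Lau \cite{Lau08}]
Over any ring in which $p$ is nilpotent, formal $p$-divisible groups are equivalent
to nilpotent displays, compatibly with Dieudonn\'e crystals and their Hodge
filtrations.
\end{theorem}

A display of height $n$ and dimension $n-1$ is locally given by a matrix
$u^{-1}\in K$, and a change of basis $g\in J$ replaces $u$ by $\sigma(g)ug^{-1}$. So
$\cD$ is the stack of such displays. Modulo $VW$, the operator
$V^\sharp=\operatorname{diag}(1,p)u$ is given by the first row of $u$. Hence the
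display is nilpotent exactly when $v$ is nilpotent. On $\cB$, nilpotence of $v$ means
that $\cG^\vee$ is formal. The theorem, applied to $\cG^\vee$, therefore identifies
the formal completions of $\cB$ and $\cD$ along $v=0$, together with $\omega$, $Q$
and $v$.

For a vector bundle $N$ on $\cB$, put
\[
R(N)=\h^*(\cB,N[v^{-1}]/N),\qquad R_k=R(\omega^{k(p-1)}).
\]
These groups only depend on the formal completion. Propositions \ref{hasse} and
\ref{tangent} thus give
\begin{align}
&v\colon R_{k-1}\xrightarrow{\ \cong\ }R_k&&(2\le k\le p-1),\label{viso}\\
&R(\Lambda^r\Theta\otimes\omega^{k(p-1)})=0&&(r\ge1,\ 1\le k\le p-n).\label{tvanish}
\end{align}

The advantage of $\cB$ is that it has a de Rham complex. Choose a smooth affine
scheme $S_0$ of dimension $n-1$ over $\ff_p$ with a map to $\cB$ which meets every
height and whose Kodaira--Spencer map is an isomorphism. An affine cover of the special
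fibre of a Shimura variety from \cite[Section III.4]{HarTay01} will do. By
Grothendieck's deformation theory \cite[Section 4]{Ill85}, the scheme $S_0$ is formally
\'etale over $\cB$, and smooth and surjective over each corresponding stack of truncated
Barsotti--Tate groups.

Hence $S_0\to\cB$ is a flat cover. The terms $S_i$ of its \v Cech nerve are cofiltered
limits of smooth affine schemes, and $\Omega^1_{S_i}=\Theta^*$. The Cartier isomorphism
is natural and commutes with filtered colimits of rings, so it holds on $S_\bullet$.
Explicitly, for a line bundle $\mathcal L$ on $\cB$, the canonical connection on
$\mathcal L^p$ gives a complex $\Omega^*\otimes\mathcal L^p$ of cosimplicial groups whose
$i$th cohomology is $\Omega^i\otimes\mathcal L$.

\begin{proposition}\label{hida}
We have $R_k=0$ for $1\le k\le p-1$.
\end{proposition}

\begin{proof}
Take $\mathcal L=\Lambda^{n-1}\Theta\otimes\omega^{p-1}$. On the formal completion,
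$\det u$ trivialises $(\omega\otimes\det Q)^{p-1}$, so
$(\Lambda^{n-1}\Theta)^{p-1}\cong\omega^{-n(p-1)}$ there. With $r=n-1-i$ we get
\[
\Omega^i\otimes\mathcal L\cong\Lambda^r\Theta\otimes\omega^{p-1},\qquad
\Omega^i\otimes\mathcal L^p\cong\Lambda^r\Theta\otimes\omega^{(p-n)(p-1)}.
\]
The Cartier isomorphism also holds after inverting $v$, and hence for the quotients
defining $R$. By (\ref{tvanish}), only $i=n-1$ contributes to either hypercohomology
spectral sequence. So the Cartier operator is an isomorphism
\[
C\colon R_{p-n}\xrightarrow{\ \cong\ }R_1.
\]
Its twists $C\colon R_{p-n+pe}\to R_{1+e}$ satisfy $C(v^{pe}x)=v^eC(x)$.

Every element of $R_1$ is killed by a power of $v$. If $R_1\ne0$, choose $x\ne0$ in
$R_1$ with $v^mx=0$ and $m\ge1$ as small as possible. Then $x'=C(v^{p-n-1}x)$ is
non-zero by (\ref{viso}). But $p-n-1\ge1$, so
\[
v^{m-1}x'=C\bigl(v^{p(m-1)+p-n-1}x\bigr)=0.
\]
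This contradiction shows that $R_1=0$. The other cases follow from (\ref{viso}).
\end{proof}

Taking the formal group of $\cG$ gives a map $\pi\colon\cB\to\cM_n\otimes\ff_p$. It is
flat by Landweber's criterion, since $v_1,v_2,\dots$ is a regular sequence on $S_0$. Let
$\cN_h$ be the sheaf given by the comodule
$v_h^{-1}BP_*/(p,v_1^\infty,\dots,v_{h-1}^\infty)$. The groups
$\h^*(\cM_n,\cN_h\otimes\omega^j)$ do not depend on $n\ge h$.

\begin{lemma}\label{strata}
For $2\le h\le n$ and $\cF=\cN_h\otimes\omega^j$ there is an isomorphism
\[
\h^*(\cM_n,\cF)\otimes\h^*(\GL_{n-h}(\zz_p),\ff_p)\cong\h^*(\cB,\pi^*\cF).
\]
\end{lemma}

\begin{proof}
Put $m=n-h$. Where $v_1,\dots,v_{h-1}$ are nilpotent and $v_h$ is invertible, $\cG$ is
an extension of an \'etale group of height $m$ by its formal part. The \'etale quotient
defines a $\GL_m(\zz_p)$-torsor, and cup product gives a natural map from left to right.
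By d\'evissage and filtered colimits, it suffices to check that this map is an
isomorphism for sheaves $\cF$ on the stratum where $v_1,\dots,v_{h-1}$ are zero. We may
also extend scalars to $\overline{\ff}_p$.

Let $\cG_h$ be the formal group of height $h$ and $\mathbb S_h$ its automorphism group.
On the stratum, $\cG$ is fpqc locally isomorphic to
$\cG_h\oplus(\mathbb Q_p/\zz_p)^m$. Indeed, both ends of the extension are locally
constant, and it is split by lifting a basis of the Tate module. So the stratum of $\cB$
is the classifying stack of
\[
(\mathbb S_h\times\GL_m(\zz_p))\ltimes U,\qquad U=\Hom(\zz_p^m,T_p\cG_h),
\]
and $\pi$ is the projection to $B\mathbb S_h$. The Cartier dual of $U$ is the formal Lie
group $\cG_h^\vee\otimes\zz_p^m$, where $\cG_h^\vee$ has dimension $h-1$. The Koszul
resolution over its ring of functions gives
\[
\h^i(U,\overline{\ff}_p)=\Lambda^i(\Lie\cG_h^\vee\otimes\ff_p^m).
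\]
For $i>0$ this has no $\GL_m(\zz_p)$-cohomology, by Lemma \ref{etale}. The
Hochschild--Serre spectral sequence and the K\"unneth formula finish the proof.
\end{proof}

\begin{theorem}\label{ext}
Let $n\ge1$, $p>n+1$ and $0<k<p$. Then $\h_n^{1,kq}\cong\zz/p$, and $\h_n^{s,kq}=0$ for
$s\ne1$.
\end{theorem}

\begin{proof}
Put $j=k(p-1)$. We first show by induction on $n\ge2$ that $\cN_n\otimes\omega^j$ has no
cohomology. Pulling back the mod $p$ chromatic resolution gives an exact sequence
\[
0\to\cO[v^{-1}]/\cO\to\pi^*\cN_2\to\dots\to\pi^*\cN_n\to0
\]
on $\cB$. Twist it by $\omega^j$. The first term is then acyclic by Proposition
\ref{hida}. The terms with $2\le h<n$ are acyclic by induction and Lemma \ref{strata}.
So the last term is acyclic, and Lemma \ref{strata} with $h=n$ gives the claim.

Multiplication by $p$ on $M^n=v_n^{-1}BP_*/(p^\infty,\dots,v_{n-1}^\infty)$ is surjective
with kernel $\cN_n$. Hence $p$ acts invertibly on the torsion group $\Ext^{*,kq}(M^n)$,
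which must be zero. The chromatic spectral sequence now gives
$\h_n^{*,kq}\cong\h_1^{*,kq}$, and the case $n=1$ is classical \cite{MRW77}.
\end{proof}

The range of $k$ cannot be extended, since $\beta_1\in\h_n^{2,pq}$ is non-zero for
$n\ge2$.

\section{A periodicity class}\label{periodicity}

From now on $p$ is arbitrary. To construct invertible objects we need classes with
$t-s=-1$, and none of these come from $BP_*$. In this section we supply a class of
negative stem by which to multiply. If $C$ is a group of order $p$ and $c$ generates
$\h^2(C,\zz)$, then $c^{p-1}$ does not depend on the choice of $c$.

\begin{definition}
A class $z\in\h_n^{N,0}$ is a \textbf{periodicity class} if $N=qp^a$ for some $a$ and the
following holds. Whenever a group $C$ of order $p$ acts faithfully on a formal group of
height at most $n$ over a field $\kappa$ of characteristic $p$, the class $z$ restricts
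to $c^{N/2}\in\h^N(C,\kappa)$.
\end{definition}

Let $E_*$ be the coefficient ring of Morava $E$-theory of height $n$, and let
$\mathbb G_n=\mathbb S_n\rtimes\operatorname{Gal}(\ff_{p^n}/\ff_p)$. We put $v_0=p$.

\begin{lemma}\label{quillen}
Let $0\le i\le n$. A homogeneous class of positive cohomological degree in
$\h^*(\mathbb G_n,E_*/I_i)[v_i^{-1}]$ is nilpotent if its restriction to each subgroup of
order $p$ in $\mathbb S_n$ is nilpotent.
\end{lemma}

\begin{proof}
By Galois descent we may restrict to $\mathbb S_n$. This group has $p$-rank at most one
and finitely many conjugacy classes of finite subgroups. On a finite group, nilpotence is
detected by elementary abelian subgroups, for any ring of coefficients
\cite{QuiVen72, Car00}. After taking a power and multiplying by a power of $v_i$, we
therefore have a class $y\in\h^*(\mathbb S_n,E_*/I_i)$ which vanishes on all finite
subgroups.

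By \cite{Sym07}, the trivial module $\zz_p$ has a resolution of some finite length $d$ by
summands of modules $\zz_p[[X]]$, where $X$ is a profinite $\mathbb S_n$-space with
finite stabilisers. Let $R=E_*/(I_i+I_n^m)$, which is discrete. The image of $y$ in the
ring $\h^*(\mathbb S_n,\operatorname{Map}_{cts}(X,R))$ vanishes on every orbit. It is
thus zero locally on the profinite space $X/\mathbb S_n$, and so it is zero. The spectral
sequence of the resolution gives $y^{d+1}=0$ in $\h^*(\mathbb S_n,R)$. These groups are
finite in each bidegree, so we may pass to the limit over $m$.
\end{proof}

We recall the algebraic chromatic square. For a finitely generated comodule $M$, let
$\widehat C(M)$ be the continuous cochains of $\mathbb G_n$ in $E_*\otimes_{\cI}M$. Extend
this exact, lax monoidal functor by filtered colimits. Let $L_{n-1}$ be restriction to
$\cM_{n-1}$ followed by derived pushforward. By Morava's change of rings theorem,
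$\widehat C$ computes Ext for $I_n$-torsion comodules, and hence for the fibre of
$\cI\to L_{n-1}\cI$. This gives a long exact sequence
\begin{equation}\label{mv}
\dots\to\h_n^{*,*}\to\h_{n-1}^{*,*}\oplus\h^*(\mathbb G_n,E_*)\to O_0\to\dots
\end{equation}
where $O_i$ denotes the ring $\h^*\widehat C(L_{n-1}(\cI/I_i))$. We have $O_n=0$ and
\[
O_i[v_i^{-1}]=\h^*(\mathbb G_n,E_*/I_i)[v_i^{-1}]\qquad(i<n).
\]
The kernel of $O_i\to O_{i+1}$ is $v_iO_i$. By descending induction, a class in $O_0$ is
therefore nilpotent if it is nilpotent in each $O_i[v_i^{-1}]$.

\begin{proposition}\label{periodic}
Periodicity classes exist for all $p$ and $n$.
\end{proposition}

\begin{proof}
We use induction on $n$, starting with the zero class for $n=0$. Let $z'$ be a periodicity
class on $\cM_{n-1}$.

On $\mathbb G_n$ we use Venkov's construction. Choose a torsion-free open normal subgroup
of index $p^{a+1}e$ with $p\nmid e$ and $a\ge0$. On a subgroup of order $p$, the regular
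representation of the quotient has total Chern class $(1-c^{p-1})^{p^ae}$. So a unit
multiple of one of its Chern classes gives $z''\in\h^{qp^a}(\mathbb G_n,E_0)$ restricting
to $c^{(p-1)p^a}$ on each such subgroup. By taking $p$th powers we may assume that $z'$ and
$z''$ have the same degree $N>n^2$. Their difference $y\in O_0$ is then $p$-power torsion,
as $\mathbb G_n$ has virtual cohomological dimension $n^2$.

We claim that $y$ is nilpotent. By Lemma \ref{quillen} it suffices to check this in
$\h^*(C,R)$, where $C\subset\mathbb S_n$ has order $p$ and $R$ is the degree zero part of
$v_i^{-1}E_*/I_i$ for some $0<i<n$. There $y=rc^{N/2}$ with $r\in R^C$. Let $R\to\kappa$ be
a $C$-invariant map to a field. Then $C$ acts on the formal group over the image of $E_0$ in
$\kappa$. The action is faithful, because it is faithful modulo the maximal ideal. So $z'$
and $z''$ agree in $\h^N(C,\kappa)$, and $r$ maps to zero in $\kappa$. It follows that $C$
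acts freely on $\operatorname{Spec}R[r^{-1}]$, so the trace is surjective there. Hence a
power of $r$ is a trace, which proves the claim.

As in \cite{HopSmi98}, the binomial theorem now gives $(z''+y)^{p^m}=(z'')^{p^m}$ for large
$m$. So $(z')^{p^m}$ and $(z'')^{p^m}$ glue by (\ref{mv}) to a periodicity class.
\end{proof}

\section{Twisting the unit}\label{twisting}

A class in $\h_n^{s+1,s}$ is only the leading term of an invertible object. Here we find
classes for which the higher terms exist. Let $C^{*,*}$ be the cobar complex computing
$\h_n^{*,*}$. It comes from a cosimplicial commutative ring, so its product extends to an
$E_\infty$-structure.

\begin{definition}
Let $x\in\h_n^{s+1,t}$ with $s$ even. A \textbf{twisting sequence} for $x$ consists of
cochains $x_m\in C^{ms+1,mt}$, for $m\ge1$, such that $x_1$ represents $x$ and
\[
dx_m+\sum_{0<i<m}x_ix_{m-i}=0.
\]
\end{definition}

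Given $x_1,\dots,x_{m-1}$, the obstruction to finding $x_m$ is a cohomology class of
bidegree $(ms+2,mt)$. The definition makes sense in any graded dg algebra. It describes a
map out of a cofibrant graded dg algebra, so twisting sequences can be transported along
$A_\infty$-maps.

\begin{lemma}\label{triple}
\begin{enumerate}
\item If $x$ has a twisting sequence and $w$ has even cohomological degree, then $xw$ has a
twisting sequence.
\item If $p$ is odd, any product of three classes of odd cohomological degree has a twisting
sequence.
\item If $p=2$ and $e\ge2$ is even, then $\bar\alpha_4\bar\alpha_1^e$ has a twisting
sequence. Here $\bar\alpha_i$ generates $\Ext^{1,2i}_{BP_*BP}(BP_*,BP_*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ring $\zz[w]$ is free associative and $C^{*,*}$ is $E_\infty$, so multiplication
gives an $A_\infty$-map $C^{*,*}\otimes\zz[w]\to C^{*,*}$. Transport the sequence
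$x_m\otimes w^m$ along it.

(2) It suffices to treat the free $E_\infty$-algebra over $\zz_{(p)}$ on three odd classes.
Its part of weight $(m,m,m)$ is a shift of the threefold tensor power of
$C_*(\Sigma_m,\mathrm{sgn})$, and the $m$th obstruction lies in homological degree $m-2$ of
this tensor power.

Write $m=ap+r$ with $0\le r<p$. The subgroup $(\Sigma_p\wr\Sigma_a)\times\Sigma_r$ has index
prime to $p$, so its homology surjects onto that of $\Sigma_m$. With sign coefficients this
homology vanishes if $r\ge2$. Otherwise it vanishes below degree $a(p-2)$, because
$\h_i(\Sigma_p,\mathrm{sgn})=0$ for $i<p-2$. For $r\le1$ we have $3a(p-2)\ge ap>m-2$. So all
obstruction groups are zero.

(3) We work in the cobar complex of $BP_*BP$. Andrews and Miller \cite{AndMil17} show that
\[
\Ext^{s,t}_{BP_*BP}(BP_*,BP_*)\longrightarrow
\ff_2[\bar\alpha_1^{\pm1},\bar\alpha_3,\bar\alpha_4]/(\bar\alpha_4^2)
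\]
is an isomorphism for $t-s<5s-10$. The $m$th obstruction has bidegree $(me+2,m(2e+8))$,
which is in this range. The only monomial of that bidegree has the form
$\bar\alpha_1^a\bar\alpha_3^{2m-1}$.

Restrict to the group $\{\pm1\}$ acting on the multiplicative formal group. The monomial
remains non-zero in $\h^*(\{\pm1\},KU_*)$, so the obstruction is detected there. But
$\{\pm1\}$ acts trivially on $KU_{i(2e+8)}$, so $\h^{ie+1}(\{\pm1\},KU_{i(2e+8)})=0$ for all
$i\ge1$. The restriction of $x_1,\dots,x_{m-1}$ can thus be made zero, one term at a time,
by gauge transformations. These do not change the obstruction class, which therefore
vanishes.
\end{proof}

\begin{proposition}\label{classes}
If $p\le n+1$, then for infinitely many $s$ there is a non-zero class in $\h_n^{s+1,s}$ with
a twisting sequence.
\end{proposition}

\begin{proof}
Let $z\in\h_n^{N,0}$ be a periodicity class. Since $p-1\le n$, we can map $\h_n^{*,*}$ to
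the Farrell--Tate cohomology $\widehat\h$ of $\mathbb G_{p-1}$ with coefficients in Morava
$E$-theory. This agrees with ordinary cohomology in high degrees. The image of $z$ is not
nilpotent, because $\mathbb S_{p-1}$ contains a subgroup of order $p$.

First let $p=2$. From $\mathbb G_1=\{\pm1\}\times\zz_2$ we get
$\widehat\h=\ff_2[\eta^{\pm1},u^{\pm2}]\otimes\Lambda(\zeta)$, where
$\bar\alpha_1\mapsto\eta$ and $\bar\alpha_4\mapsto u^4\zeta$. Homogeneous elements of this
ring are either nilpotent or invertible, so $z$ maps to a unit. Hence the classes
$\bar\alpha_4\bar\alpha_1^{lN-8}z^l$, for large $l$, are non-zero. They have stem $-1$, and
they have twisting sequences by Lemma \ref{triple}.

Now let $p$ be odd. Symonds \cite{Sym04}, see also \cite{BLLLSZ24}, showed that
\[
\widehat\h=\ff_p[\beta^{\pm1},\Delta^{\pm1}]\otimes\Lambda(\alpha,a_0,\dots,a_{p-2}).
\]
The exterior generators have cohomological degree one, $\Delta$ has bidegree
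$(0,2p(p-1)^2)$, and $\beta$ is the image of $\beta_1\in\h_n^{2,pq}$. Again $z$ maps to a
unit. We claim that
\[
\h_n^{*,*}[\beta_1^{-1}]\cong\h_{p-1}^{*,*}[\beta_1^{-1}]\cong\widehat\h.
\]
The second isomorphism follows from (\ref{mv}), since $\beta_1$ is nilpotent in
$\h_{p-2}^{*,*}$. For the first, by the chromatic spectral sequence and d\'evissage, we need
$\beta_1$ to be nilpotent in $\Ext(v_h^{-1}BP_*/I_h)$ for each $h>p-1$. There it is
represented by a cocycle involving only $t_1$. An element $g\in\mathbb S_h$ of order $p$ has
$t_1(g)=0$, as $g-1$ has valuation $1/(p-1)>1/h$. So Lemma \ref{quillen} proves the claim.

We can therefore lift $\alpha$, $a_0$ and $a_1$, up to powers of $\beta$, to $\h_n^{*,*}$.
The product $y$ of the lifts has odd stem, say $2e-1$, and is non-zero in $\widehat\h$. All
classes $y\beta_1^iz^l$ are then non-zero and have twisting sequences. Such a class has stem
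$-1$ if
\[
e+i(p^2-p-1)=lN/2.
\]
Since $p^2-p-1$ is prime to $N/2=(p-1)p^a$, there are infinitely many solutions with
$i,l>0$.
\end{proof}

It is convenient to realise these classes over the connective cover $\cI[\tau]$ of $\PI$.

\begin{proposition}\label{realise}
Let $s>0$, and let $x\in\h_n^{s+1,s}$ be non-zero with a twisting sequence. Then there is an
invertible $\cI[\tau]$-module $Y$ with homology $\cI[\tau]$ such that
$Y/\tau^s\simeq\cI[\tau]/\tau^s$ but $Y/\tau^{s+1}\not\simeq\cI[\tau]/\tau^{s+1}$.
\end{proposition}

\begin{proof}
The cobar resolution $R^*$ of $\cI$ is a dg algebra of comodules whose primitives are
$C^{*,*}$. Let $Y_r$ be $R^*[\tau]/\tau^r$ with differential $d+\sum_mx_m\tau^{ms}$. This
squares to zero by the definition of a twisting sequence. Filtering by powers of $\tau$
shows that $Y_r$ has homology $\cI[\tau]/\tau^r$. By left completeness,
$Y=\operatorname{holim}_rY_r$ has homology $\cI[\tau]$. It is free of rank one once the
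coaction is forgotten, so it is invertible. Clearly $Y/\tau^s\simeq Y_s$ is untwisted.

A map $\cI\to Y_{s+1}$ is represented by a cocycle $\sum u_i\tau^i$ with $u_i\in C^{i,i}$.
Here $u_0\in\zz_{(p)}$ and $du_s+x_1u_0=0$. Since $x\ne0$, the element $u_0$ is not a unit.
So $Y_{s+1}$ is not free.
\end{proof}

\section{Picard groups}\label{picard}

We can now combine the two halves of the paper and compare the outcome with topology.

\begin{theorem}\label{main}
Let $p$ be a prime and $n\ge1$. If $p>n+1$, then $\pic(D^1(\cA))\cong\zz$, generated by
$\PI[1]$. If $p\le n+1$, then $\pic(D^1(\cA))$ is uncountable.
\end{theorem}

\begin{proof}
Let $p>n+1$ and $s\ge1$. The group $\h_n^{s+1,s}$ vanishes unless $s=kq$. For $k<p$ it
vanishes by Theorem \ref{ext}. For $k\ge p$ it vanishes because $s\ge2p(p-1)>n^2+n$. Now
apply Proposition \ref{obstruction}.

Let $p\le n+1$. Propositions \ref{classes} and \ref{realise} give integers $s_1<s_2<\dots$
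and invertible $\cI[\tau]$-modules $Y^{(i)}$ which are trivial modulo $\tau^{s_i}$ but not
modulo $\tau^{s_i+1}$. For a set $S$ of positive integers, use these trivialisations to form
\[
Y_S=\operatorname*{holim}_i\Bigl(\bigotimes_{l\in S,\ l<i}Y^{(l)}\Bigr)\big/\tau^{s_i}.
\]
This has homology $\cI[\tau]$, so it is invertible. Suppose that $S$ and $S'$ first differ
at $i$. Then $Y_S\otimes Y_{S'}^{-1}$ agrees with $(Y^{(i)})^{\pm1}$ modulo $\tau^{s_i+1}$,
so $Y_S\not\simeq Y_{S'}$. Finally, $Y_S$ is the connective cover of the invertible object
$Y_S[\tau^{-1}]$ of $D^1(\cA)$. So these objects are pairwise non-isomorphic.
\end{proof}

\begin{theorem}\label{top}
If $p>n+1$, then $\pic(\Ho(L_n\mathcal S))\cong\zz$, generated by $L_nS^1$.
\end{theorem}

\begin{proof}
Let $X$ be invertible. By \cite[Theorem 2.4]{HovSad99}, exactly one suspension of $X$ has
$E(n)$-homology isomorphic to $\cI$ as a comodule, and we replace $X$ by it. The
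$E(n)$-based Adams spectral sequence for $X$ then has $E_2$-term $\h_n^{*,*}$. It has a
horizontal vanishing line and converges to $\pi_*X$. The differential $d_r(1)$ lies in a
subquotient of $\h_n^{r,r-1}$, which we have just shown to be zero. So $1$ is realised by an
$E(n)$-equivalence $S^0\to X$.
\end{proof}

The other half of Theorem \ref{main} rules out any analogue of Ganter's isomorphism at small
primes, even one that is not natural.

\begin{corollary}
If $p\le n+1$, there is no equivalence $\mathcal R\colon D^1(\cA)\to\Ho(L_n\mathcal S)$ with
$\mathcal R(X\wedge^L_{\PI}Y)\cong\mathcal R(X)\wedge^L\mathcal R(Y)$ for all $X$ and $Y$.
\end{corollary}

\begin{proof}
Such an equivalence would identify the Picard groups. Invertible $E(n)$-local spectra are
compact, so they lie in the thick subcategory generated by $L_nS^0$. As $\pi_*L_nS^0$ is
countable, this subcategory has only countably many isomorphism classes.
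\end{proof}

For $p\le n+1$ we have not determined the structure of the uncountable group
$\pic(D^1(\cA))$, and we make no claim about the structure of $\pic(\Ho(L_n\mathcal S))$.
The classes of Section \ref{twisting} have arbitrarily high filtration, so almost none of
them can detect invertible spectra. Whether the bound in Theorem \ref{top} is sharp at every
height is a question about Adams differentials, which we leave open.

\end{document}
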